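\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\def\P{\mathbb{P}}\def\E{\mathbb{E}}\def\Q{\mathbb{Q}}
\def\EE{\mathcal{E}}\def\GG{\mathcal{G}}\def\II{\mathcal{I}}
\def\HH{\mathsf{H}}\def\DD{\mathsf{D}}\def\ep{\varepsilon}
\def\ab{\mathrm{ab}}\def\mix{\mathrm{mix}}\def\HS{\mathrm{HS}}
\def\tr{\operatorname{tr}}\def\Ind{\operatorname{Ind}}
\def\tO{\widetilde\Omega}

\begin{document}
\title{Cutoff for random Cayley graphs of sublogarithmic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Cayley graph of an arbitrary finite group $G$ with respect to $k$ independent uniform elements and their inverses. We show that the simple random walk exhibits cutoff with high probability whenever $k\ge(\log|G|)^{0.999}$, $\log k\ll\log|G|$, and $k$ exceeds the rank of $G$ by a constant factor. For general groups, and for general nilpotent groups, this was known only when $k$ is at least a large multiple of $\log|G|$.

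The mixing time is the larger of $\log_k|G|$ and the mixing time of the projection to $[N,N]\backslash G$, for a subgroup $N$ of small index. We deduce that the formula of Hermon and Huang for the cutoff time on nilpotent groups of bounded rank and step remains valid, in the whole range of $k$, when the rank and step diverge slowly enough.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation and Objectives of Paper}

Let $Z_1,\dots,Z_k$ be independent uniform elements of a finite group $G$, and let $X=(X_t)_{t\ge0}$ be the simple random walk on the Cayley graph generated by $Z_1^{\pm1},\dots,Z_k^{\pm1}$. We ask whether $X$ exhibits cutoff as $|G|\to\infty$, and which part of the structure of $G$ determines its mixing time.

\subsubsection{Motivations}\leavevmode

\medskip\noindent\textit{Cutoff without structural assumptions.}
Aldous and Diaconis \cite{AD} conjectured that cutoff occurs for every group when $k\gg\log|G|$ and $\log k\ll\log|G|$. For nilpotent groups of bounded rank and step, Hermon and Huang \cite[Theorem 1]{HH} proved cutoff in the larger range $1\ll\log k\ll\log|G|$, at time
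\begin{equation}\label{HHtime}
\max\{\log_k|G|,\ t_0(k,|G_\ab|)\}.
\end{equation}
Here $G_\ab=G/[G,G]$, and $t_0(k,n)$ is the time at which the rate $1$ simple random walk on $\mathbb Z^k$ has entropy $\log n$. Zhu \cite{Zhu} recently proved cutoff for all finite groups when $k\ge2^{14}\log|G|$ and $\log k\ll\log|G|$.

Zhu's argument uses two features of that range: the graph is an expander \cite{AR}, and most generators used before the mixing time are used only once. Neither is available when $k\le(\log|G|)^{1-c}$. The walk needs about $\log_k|G|$ steps at the least, so it uses a typical generator many times, and the spectral gap of a cyclic group is at most of order $|G|^{-2/k}$.

\medskip\noindent\textit{The role of the abelianization.}
Formula \eqref{HHtime} cannot hold in general. The abelianization of a dihedral group has at most four elements, while its mixing time is governed by its large cyclic subgroup \cite{HR}. One may ask what should replace $G_\ab$.

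\subsubsection{Objectives} We have two aims.

\smallskip\noindent\textbf{(i) Prove cutoff for all groups below the Alon--Roichman threshold.} We remove the structural assumptions on $G$ in a range of $k$ that extends below $\log|G|$ by a power of $\log|G|$.

\smallskip\noindent\textbf{(ii) Extend the reduction to the abelianization.} We show that the abelianization of a single subgroup takes over the role of $G_\ab$.

\subsection{Definitions and Notation}

The walk $X$ starts at the identity and jumps at rate $1$. At each jump it is multiplied on the right by $Z_a^{\pm1}$, where the index $a\in[k]$ and the sign are uniform. Let $P$ be the transition matrix of one jump, $d(t)$ the total variation distance of $X_t$ from uniform given $Z=(Z_a)$, and $t_\mix(\ep)=\inf\{t:d(t)\le\ep\}$.

\begin{definition}
The walk \emph{exhibits cutoff with high probability} (whp) at a deterministic time $t_*=t_*(k,G)$ if $t_\mix(\ep)/t_*\to1$ in probability for each fixed $\ep\in(0,1)$.
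\end{definition}

For $N\le G$ write $N'=[N,N]$. The walk projects to the coset space $N'\backslash G$. Let $d_N(t)$ be the total variation distance of this chain from uniform, from the worst starting point, and let $t^N_\mix=\inf\{t:d_N(t)\le1/4\}$. Then $d_N\le d$. The choice $N=G$ gives the walk on $G_\ab$.

The \emph{rank} $r(G)$ is the least size of a generating set. If $G$ is nilpotent of step $L$, with lower central series $(G_i)$, put $\bar r(G)=\sum_{i\le L}r(G_i/G_{i+1})$. This is bounded when the rank and step are bounded.

We write $a\ll b$ for $a/b\to0$, and $C$ for an absolute constant that may change between occurrences. Densities and $L^p$ norms refer to the uniform probability measure. Representations are complex and unitary, and $\HH$ denotes entropy.

\medskip\noindent\textbf{Assumptions.} Throughout, $|G|\to\infty$ and, for a fixed $\eta>0$,
\begin{equation}\label{standing}
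k\ge(1+\eta)\,r(G)\qquad\text{and}\qquad1\ll\log k\ll\log|G|.
\end{equation}
The graph is disconnected if $k<r(G)$. The first condition is automatic if $k\ge2\log|G|$.

\subsection{Overview of Main Results}

\subsubsection{Cutoff on General Finite Groups}

\begin{theorem}\label{main}
Let $G$ be any finite group. If \eqref{standing} holds and $k\ge(\log|G|)^{0.999}$, then the walk exhibits cutoff whp at a deterministic time.
\end{theorem}

\subsubsection{Reduction to the Abelianization of a Subgroup}

\begin{theorem}\label{reduction}
Every finite group $G$ has a subgroup $N$ with $\log[G:N]\le\lceil(\log|G|)^{0.3}\rceil$ and the following property. If \eqref{standing} holds and $k\ge(\log|G|)^{0.99}$, then for each fixed $\ep\in(0,1)$,
\[
\frac{t_\mix(\ep)}{\max\{\log_k|G|,\ t^N_\mix\}}\longrightarrow1\quad\text{in probability.}
\]
\end{theorem}

Thus convergence is abrupt in this larger range too, around a time that may depend on $Z$. When $\bar r(G)$ is not too large one can take $N=G$. This leads to the following result, which contains \cite[Theorem 1]{HH}.

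\begin{theorem}\label{nilpotent}
Let $G$ be nilpotent with $\bar r(G)\le(\log|G|)^{1/250}$. For every $k$ satisfying \eqref{standing}, the walk exhibits cutoff whp at the time \eqref{HHtime}.
\end{theorem}

\begin{remark}
The exponents have not been optimized. It is natural to expect cutoff under \eqref{standing} alone for all nilpotent groups. We do not prove this, and we do not treat $k-r(G)=o(k)$. The classification of finite simple groups enters through Lemma \ref{cfsg} and through a theorem of Lubotzky used in Lemma \ref{good}.
\end{remark}

\subsubsection{Our Methodology}\leavevmode

\smallskip\noindent\textbf{(i) Large representations} (Section \ref{s:large}). In an irreducible representation of large dimension, $P$ has norm $k^{-1/2+o(1)}$ once a few generators are deleted. We prove this with failure probability $o(1/|G|)$, although $k$ may be much smaller than $\log|G|$. These representations account for the term $\log_k|G|$.

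\smallskip\noindent\textbf{(ii) Small representations} (Section \ref{s:small}). A tensor product argument shows that any family of small representations has a sizeable subfamily with one-dimensional constituents on a common subgroup. This allows us to choose $N$ so that few small representations of $N$, counted up to twisting, are nontrivial on $N'$.

\smallskip\noindent\textbf{(iii) The abelian cover} (Section \ref{s:cover}). The graph $N'\backslash G$ is an abelian cover of the expander $N\backslash G$, but its own spectral gap can be tiny. We show that the information content of the walk is concentrated, and that the product of the gap and the mixing time exceeds its fluctuations. The second step uses the invariance of the law of $Z$ under Nielsen moves.

\subsection{Historic Overview}

\subsubsection{Random Cayley Graphs}
When $\log\log|G|\ll\log k\ll\log|G|$, every group exhibits cutoff whp at time $\log_k|G|$. This goes back to Dou and Hildebrand \cite{DH}; see \cite[\S1.3.1]{HOT} and \cite{Zhu}. Hermon and Olesker-Taylor treated abelian groups with $k-r(G)\gg1$ \cite{HOT} and unitriangular groups \cite{HOTu}. Hermon, Huang and Salez \cite{HHS} reduced mixing on a nilpotent group to its abelianization, for arbitrary generators, under a degree condition. Abelianizations of subgroups appear as obstructions to expansion in \cite{LW}, and are compared with representation growth in \cite{MW,Jez}.

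\subsubsection{The Entropic Methodology and Other Tools}
The restriction to typical words before an $L^2$ estimate follows \cite{HOT,HH}. Deducing cutoff from concentration of information and a spectral gap is due to Salez \cite{Sal}. In Lemma \ref{conc} we condition on a short window, so that resampling it only translates the walk. Zhu \cite{Zhu} uses this device in different coordinates, and also obtains a deterministic cutoff time from the Efron--Stein inequality. Lemma \ref{deletion} is a form of the deletion method \cite{JR}. The extremal choice of $N$ is in the spirit of \cite{CD}, and Nielsen moves are the moves of the product replacement algorithm \cite{LP}.

\medskip\noindent\textbf{Parameters.} In Sections \ref{s:large}--\ref{s:cover} we write $\ell=\log|G|$, fix $c\in(0,1/100]$, assume
\begin{equation}\label{range}
\ell^{1-c}\le k\le\ell^{O(1)},
\end{equation}
take $\ell$ large, and set
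\[
m=\lceil\ell^{1.02c}\rceil,\qquad\Delta=3m^7\log m,\qquad\Lambda=\lceil\ell^{30c}\rceil .
\]
An irreducible representation is \emph{large} if its dimension is at least $e^\Delta$, and \emph{small} otherwise. Error terms are uniform in the time parameter.

\section{Representations of Large Dimension}\label{s:large}

Let $f^{\rm large}$ be the projection of $f\in L^2(G)$ to the isotypic components of the large representations. The goal of this section is the following.

\begin{prop}\label{large}
Fix $\ep\in(0,1)$. Whp, for every $t\ge(1+\ep)\log_k|G|$, the density of $X_t$ dominates a function $f\ge0$ with $\|f\|_1=1-o(1)$ and $\|f^{\rm large}\|_2=o(1)$.
\end{prop}

Given a representation $\rho$ and $S\subseteq[k]$, put $A_S=\sum_{a\in S}(\rho(Z_a)+\rho(Z_a)^*)$.

\begin{prop}\label{norm}
Fix $\ep>0$. Whp, every large $\rho$ has a set $R_\rho$ of at most $\ell^{1-1.01c}$ indices such that $\|A_S\|\le k^{1/2+\ep}$ for all $S\subseteq[k]\setminus R_\rho$.
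\end{prop}

\begin{proof}[Proof of Proposition \ref{large} given Proposition \ref{norm}]
Let $n=\lceil(1+\ep/2)\log_k|G|\rceil$, which has order $\ell/\log\ell$. Split $[k]$ as evenly as possible into $\kappa=\min\{k,\lceil\ell\rceil\}$ classes $C_j$. Let $\nu$ be the law after $n$ jumps, restricted to the event that no class is used more than $\ell^c$ times. A class is used $o(\ell^c)$ times on average, so $\nu$ has mass $1-o(1)$ by Chernoff's bound.

Apply Proposition \ref{norm} with $\ep/10$ and fix a large $\rho$. The sum of $\rho(w)$ over the words $w$ with class counts $(n_j)$ is the coefficient of $\prod z_j^{n_j}$ in $(\sum_jz_jA_{C_j})^n$. Take $|z_j|=1/k$ if $C_j$ meets $R_\rho$, and $|z_j|=1$ otherwise. Separating positive and negative real and imaginary parts and using convexity, we get $\|\sum_jz_jA_{C_j}\|\le4k^{1/2+\ep/10}+2$. Cauchy's estimate, summed over the class counts, gives
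\[
\|\rho(\nu)\|\le\binom{n+\kappa}{n}k^{\ell^c|R_\rho|}\Big(\frac{4k^{1/2+\ep/10}+2}{2k}\Big)^n=k^{-(1/2-\ep/10-o(1))n}.
\]
By Plancherel's formula, the density $f_0$ of $\nu$ satisfies $\|f_0^{\rm large}\|_2^2\le|G|\max_{\rho\text{ large}}\|\rho(\nu)\|^2=o(1)$. With probability $1-o(1)$ the walk makes at least $n$ jumps by time $t$. Convolving $f_0$ with the sub-probability law of the remaining jumps gives $f$.
\end{proof}

\subsection{Preliminaries}
For the rest of the section fix a large $\rho$, with character $\chi$ and dimension $d$. Let $\tau=d^{-1}\tr$. For a word $w$ in the generators write $\tau(w)=\tau(\rho(w))$.

\begin{lemma}\label{deletion}
Let $(B_\alpha)$ be events, with $B_\alpha$ determined by $(Z_a)_{a\in T_\alpha}$ for a nonempty set $T_\alpha$. Suppose $\kappa>0$ and $\sum_\alpha\P(B_\alpha)e^{\kappa|T_\alpha|}\le1$. Then, except with probability $e^{1-\kappa u}$, some set $E$ of fewer than $u$ indices meets $T_\alpha$ for every $B_\alpha$ that occurs.
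\end{lemma}
\begin{proof}
Take a maximal family of occurring events with disjoint index sets, and let $E$ be the union of these sets. By independence $\E e^{\kappa|E|}\le\prod_\alpha(1+\P(B_\alpha)e^{\kappa|T_\alpha|})\le e$. Now use Markov's inequality.
\end{proof}

\begin{lemma}\label{crossing}
Let $x,y$ be independent and uniform in $G$, let $U_1,\dots,U_4$ be fixed unitaries, and let $|f|,|g|\le1$. For any signs,
\[
\big|\E\,f(x)g(y)\,\tau\big(\rho(x)^{\pm1}U_1\,\rho(y)^{\pm1}U_2\,\rho(x)^{\pm1}U_3\,\rho(y)^{\pm1}U_4\big)\big|\le1/d .
\]
\end{lemma}
\begin{proof}
Write the product as $a_1b_1a_2b_2$, with $a_i$ depending on $x$ and $b_i$ on $y$. Its trace pairs the entries of $a_1\otimes a_2$ with a permutation of those of $b_1\otimes b_2$. So the left side is at most
$d^{-1}\|\E f(x)a_1\otimes a_2\|_\HS\,\|\E g(y)b_1\otimes b_2\|_\HS$.
With $x'$ an independent copy of $x$, the square of each norm is at most $\E|\chi(x^{-1}x')|^2=1$.
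\end{proof}

\subsection{A Moment Estimate}

\begin{lemma}\label{moment}
Let $k^{1/3}/3\le s\le k$ and $|S|\le s$. Except with probability $e^{1-mu/20}$, there is $E\subseteq S$ with $|E|<u$ and $\tau(A_{S\setminus E}^{2m})\le(Cs)^m$.
\end{lemma}
\begin{proof}
The \emph{shape} of a word of length $2m$ consists of its signs and the partition of its positions into blocks of equal index. A word $w$ with a singleton block is uniform in $G$. Hence $\E|\tau(w)|^2=d^{-2}$, and $\P(|\tau(w)|>d^{-1/2})\le1/d$.

Two blocks of size two \emph{cross} if their positions alternate. For each shape without singletons, fix a maximal family of disjoint crossing pairs of blocks. Let $g\le m/2$ be the number of pairs, and call their $2g$ blocks \emph{special}. If $g\ge1$, a \emph{test} assigns $3m^5$ indices to each special block and one index to each other block, all distinct. It uses $h$ indices, where $m^5\le h\le7gm^5$. Let $F$ be the average of $\tau(w)$ over all ways of choosing one assigned index for each block.

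Let $M=m^6$, and expand $\E|F|^{2M}$ as an average over $2M$ independent choices of words. Suppose that, for some crossing pair, a pair of indices $(a,b)$ is chosen by exactly one word. Each other word then involves at most one of $Z_a,Z_b$. Conditioning on the remaining generators, Lemma \ref{crossing} bounds the term by $1/d$. Otherwise each crossing pair takes at most $M$ distinct values among the $2M$ words. For one crossing pair this has probability at most
$\binom{9m^{10}}{M}(M/(9m^{10}))^{2M}\le(e/(9m^4))^M$,
and different crossing pairs are independent. Since $\log d\ge\Delta$,
\[
\P(|F|>m^{-2g})\le m^{4gM}\big(d^{-1}+(e/(9m^4))^{gM}\big)\le2e^{-gM}\le2e^{-mh/7}.
\]
There are at most $k^{2h}$ tests on $h$ indices, and at most $(2k)^{2m}$ words. So Lemma \ref{deletion} applies with $\kappa=m/20$. It gives $E$ such that, within $S'=S\setminus E$, all words with a singleton have $|\tau(w)|\le d^{-1/2}$ and all tests have $|F|\le m^{-2g}$.

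If $|S'|<4m^6$, then $\|A_{S'}\|\le8m^6\le\sqrt s$ and we are done. Otherwise, averaging over tests shows that the mean of $\tau(w)$ over the words in $S'$ of a given shape without singletons has modulus at most $m^{-2g}$. This is trivially true for $g=0$ as well.

A shape with $m-i$ blocks and no singletons has at most $6i$ positions in blocks of size greater than two. To specify it, choose the signs, the type of each position (in such a block, special, or neither), the partition of the first type, the pairing of the second, and a non-crossing pairing of the third. This gives at most $144^m(2m)^{6i+2g}$ shapes with parameters $i,g$. Since $(2m)^6\le s$,
\[
\tau(A_{S'}^{2m})\le(2k)^{2m}d^{-1/2}+\sum_{i,g\le m}144^m(2m)^{6i+2g}s^{m-i}m^{-2g}\le(Cs)^m.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{norm}}
By Lemma \ref{moment}, the large eigenvalues occupy a subspace of relative dimension at most $e^{-m}$. We use further generators to shrink this subspace to zero. Let $q=\lceil5\log\ell\rceil$.

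\begin{lemma}\label{shrink}
Let $k^{1/3}/3\le s\le k$, and let $S_1,\dots,S_q$ be disjoint sets of at most $s$ indices each. Except with probability $q\exp(1-ms/(20q^{12}))$, there are sets $E_i\subseteq S_i$ with $|E_i|<s/q^{12}$ and orthogonal projections $Q_i$ with $\sum_iQ_i=I$ such that $\|Q_iA_{S_i\setminus E_i}\|\le C\sqrt s$ for all $i$.
\end{lemma}
\begin{proof}
We construct projections $I=\Pi_0\ge\Pi_1\ge\dots\ge\Pi_q$, where $\Pi_i$ depends only on the generators in $S_1\cup\dots\cup S_i$, and set $Q_i=\Pi_{i-1}-\Pi_i$. Take $E_1$ from Lemma \ref{moment}, and let $\Pi_1$ be the spectral projection of $A_{S_1\setminus E_1}$ for eigenvalues of modulus above $C\sqrt s$. If $C$ is large enough, then $\tau(\Pi_1)\le e^{-m}$.

Suppose $\Pi=\Pi_{i-1}$ has $\tau(\Pi)=\delta\le e^{-m}$. For uniform $z$, Schur's lemma gives $\E\|\Pi\rho(z)\Pi\|_\HS^2=\delta^2d$. So for distinct $a,b\in S_i$, the bounds
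\[
\|\Pi\rho(Z_a^{\pm1}Z_b^{\pm1})\Pi\|_\HS^2\le\delta^{3/2}d
\]
hold except with conditional probability $4e^{-m/2}$. Lemma \ref{deletion}, with $\kappa=m/20$, gives $E_i$ outside which they hold for all pairs. Separating the terms with $a=b$, write $\Pi A_{S_i\setminus E_i}^2\Pi=B_0+B$, where $\|B_0\|\le4s$ and $\|B\|_\HS^2\le16s^4\delta^{3/2}d$. Let $\Pi_i$ be the spectral projection of the self-adjoint operator $B$ for eigenvalues of modulus above $s$. Then
\[
\|Q_iA_{S_i\setminus E_i}\|^2\le5s\qquad\text{and}\qquad\tau(\Pi_i)\le16s^2\delta^{3/2}\le\delta^{5/4}.
\]
Finally $\tau(\Pi_q)\le\exp(-m(5/4)^{q-1})<1/d$, so $\Pi_q=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{norm}]
Call $S$ \emph{bad} if $\|A_S\|>k^{1/4+\ep}|S|^{1/4}$. A bad set has size $s\ge k^{1/3}/3$. Suppose $S$ is bad and none of its proper subsets is. Take a unit vector $v$ with $A_Sv=\lambda v$ and $|\lambda|=\|A_S\|\ge k^\ep\sqrt s$.

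Assign each index of $S$ to one of $S_1,\dots,S_q$ uniformly and independently. Averaging over this assignment only,
\[
\E\sum_i\|qA_{S_i}v-\lambda v\|^2=q(q-1)\sum_{a\in S}\|A_{\{a\}}v\|^2\le4q^2s.
\]
So with probability at least $1/2$ we have $\|qA_{S_i}v-\lambda v\|\le3q\sqrt s$ for all $i$. In that case the conclusion of Lemma \ref{shrink} fails. Indeed, it would give $\|A_{E_i}\|\le q^{-3}|\lambda|$ by minimality, hence
\[
|\lambda|\,\|Q_iv\|\le3q\sqrt s+q\|A_{E_i}\|+q\|Q_iA_{S_i\setminus E_i}\|\le2q^{-2}|\lambda|,
\]
and summing over $i$ would give $1\le2/q$.

The assignment is independent of $Z$. Therefore a given set of size $s$ is a minimal bad set with probability at most $2q\exp(1-ms/(20q^{12}))\le e^{-ms/q^{13}}$. Apply Lemma \ref{deletion} with $\kappa=m/q^{14}$ and $u=2\ell/\kappa\le\ell^{1-1.01c}$. Except with probability $e^{1-2\ell}$, a set $R_\rho$ of fewer than $u$ indices meets every minimal bad set, and so every bad set. There are at most $e^\ell$ choices of $\rho$.
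\end{proof}

\section{Reduction to the Abelianization of a Subgroup}\label{s:small}

\begin{definition}
A subgroup $N\le G$ is \emph{admissible} if $\log[G:N]\le\Lambda$ and
$\log[N':H']\le(\ell/\Lambda)\log[N:H]$ for every $H\le N$.
\end{definition}

A subgroup that minimizes $\log|N'|+(\ell/\Lambda)\log[G:N]$ is admissible, as one sees by comparing it with $G$ and with $H$.

\begin{prop}\label{reduce}
Let $N$ be admissible and fix $\ep\in(0,1)$. Whp, for every $t\ge(1+\ep)\log_k|G|$,
\[
d((1+\ep)t)\le3d_N(t)+o(1).
\]
\end{prop}

The group-theoretic input is the next statement, which we prove in Section \ref{s:groups}.

\begin{prop}\label{container}
Let $(\sigma_i)$ be a finite family of small irreducible representations of a subgroup $N\le G$. There is $H\le N$ with $\log[N:H]\le C\Delta^4$ such that a fraction at least $\exp(-C\ell^{1/2}\Delta^{3/2})$ of the $\sigma_i$ have a nonzero vector fixed by $H'$.
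\end{prop}

We also use the Alon--Roichman estimate in the form given by the matrix Hoeffding inequality \cite[Theorem 1.3]{Tro}. If a representation $\pi$ of $G$ has no nonzero invariant vector, then
\begin{equation}\label{AR}
\P\Big(\Big\|\frac1{2k}\sum_a\big(\pi(Z_a)+\pi(Z_a)^*\big)\Big\|>\frac12\Big)\le2e^{-k/32}\dim\pi .
\end{equation}
For a vector $v$ in any representation $\pi$, put
\[
\EE_S(v)=\frac1{2k}\sum_{a\in S}\|\pi(Z_a)v-v\|^2 .
\]
Then $\EE=\EE_{[k]}$ is the quadratic form of $I-P$. We realize $\Ind_N^G\sigma$ as the space of functions on $G$ with $v(ng)=\sigma(n)v(g)$ for $n\in N$, with $G$ acting by right translation.

\subsection{Proof of Proposition \ref{reduce}}
Let $\Theta$ be the set of irreducible representations of $N'$ that occur in a small irreducible representation of $N$. For $\theta\in\Theta$ choose such a representation $\sigma_\theta$, and apply Proposition \ref{container} to this family. If $\sigma_\theta$ has an $H'$-fixed vector, then by Clifford's theorem so does one of the at most $e^\Delta$ conjugates of $\theta$ under $N$. At most $[N':H']$ irreducible representations of $N'$ have an $H'$-fixed vector. By admissibility,
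\begin{equation}\label{count}
B:=\sum_{\theta\in\Theta}(\dim\theta)^2\le\exp\big(3\Delta+C\ell^{1/2}\Delta^{3/2}+C\ell\Delta^4/\Lambda\big)\le\exp(\ell^{1-1.4c}).
\end{equation}

Let $\Pi$ be the projection of $L^2(G)$ to the isotypic components, for left translation by $N'$, of the members of $\Theta$. It acts on each coset $N'g$ separately and commutes with $P$. Its range contains the isotypic components of all small representations of $G$. Let $\Pi_1$ be averaging over the cosets of $N'$. We claim that whp
\begin{equation}\label{relgap}
\EE(v)\ge\|v\|^2/36\qquad\text{on the range of }\Pi-\Pi_1 .
\end{equation}

Every constituent of $\Ind_{N'}^N\theta$ has the form $\sigma_\theta\otimes\lambda$ with $\lambda$ a linear character of $N$. So it suffices to prove \eqref{relgap} for $v\in\Ind_N^G(\sigma_\theta\otimes\lambda)$ with $\theta\ne1$, in which case $\dim\sigma_\theta\ge2$. Let $\Psi(y)$ be the traceless part of $yy^*/|y|$, with $\Psi(0)=0$. This map is $3$-Lipschitz, and $\|\Psi(y)\|_\HS^2\ge|y|^2/2$. The function $\Psi\circ v$ lies in the representation induced from the action of $N$ on traceless matrices by conjugation through $\sigma_\theta$. That representation does not depend on $\lambda$, has no invariant vector, and has dimension at most $e^{\Lambda+2\Delta}$. By \eqref{AR} and \eqref{count}, whp we have for all $\theta\neq1$, $\lambda$ and $v$
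\[
\tfrac14\|v\|^2\le\tfrac12\|\Psi\circ v\|^2\le\EE(\Psi\circ v)\le9\,\EE(v).
\]
This proves \eqref{relgap}.

Let $F$ be the density of $X_t$. Take $f\le F$ from Proposition \ref{large}, and put $h=f\,\mathbf 1\{\Pi_1F\le2\}$. Then
\[
\|F-h\|_1\le2d_N(t)+o(1),\qquad\|\Pi_1h-1\|_1\le4d_N(t)+o(1).
\]
The indicator is constant on cosets of $N'$, so $\|(I-\Pi)h\|_2\le\|(I-\Pi)f\|_2\le\|f^{\rm large}\|_2=o(1)$. Since $h\ge0$, Plancherel's formula on each coset gives $\|\Pi h\|_2^2\le B\|\Pi_1h\|_2^2\le2B$. Run the walk for a further time $\ep t$ and use \eqref{relgap}:
\[
2d((1+\ep)t)\le\|F-h\|_1+\|\Pi_1h-1\|_1+\sqrt{2B}\,e^{-\ep t/36}+\|(I-\Pi)h\|_2 .
\]
As $\log B\ll\ell/\log\ell$, the right side is at most $6d_N(t)+o(1)$. \qed

\subsection{Proof of Proposition \ref{container}}\label{s:groups}

\begin{lemma}\label{cfsg}
An irreducible representation of dimension $d$ of a finite group $K$ has a one-dimensional subrepresentation on a subgroup of index at most $\exp(C\log^3d)$.
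\end{lemma}
\begin{proof}
It suffices to show that for $d\ge2$ the representation is reducible on a subgroup of index at most $\exp(C\log^2d)$. One can then pass to a constituent of dimension at most $d/2$ and repeat. We may assume that the representation is faithful. If it is induced from a proper subgroup, that subgroup has index at most $d$ and suffices. Otherwise, by Clifford's theorem, its restriction to every normal subgroup is isotypic.

Let $K_0$ be the center of $K$, and let $M/K_0$ be a minimal normal subgroup of $K/K_0$. We look for $x\in M\setminus K_0$ whose image in $K/K_0$ has at most $\exp(C\log^2d)$ conjugates. Taking determinants shows that a coset of $K_0$ contains at most $d$ conjugates of $x$. The centralizer of $x$ then has the required index, and the representation is reducible on it because $x$ is not scalar.

If $M/K_0$ is abelian, then $M$ has a faithful irreducible representation of some dimension $d_0\le d$, its center is $K_0$, and $|M/K_0|=d_0^2$. So any $x$ works. Otherwise $M/K_0=S^j$ with $S$ nonabelian simple. This group acts faithfully on $d\times d$ matrices by conjugation, so its elementary abelian subgroups have rank at most $d^2$. In particular $j\le d^2$. If $S$ is alternating of degree $n$, then also $\lfloor n/3\rfloor\le d^2$, and we take $x$ above a $3$-cycle in one factor. If $S$ is of Lie type, of rank $a$ over a field of size $q$, then $\log|S|\le Ca^2\log q$. Its nontrivial representations have dimension at least $q^{a/C}$ by \cite{LS}. Hence $|S|\le\exp(C\log^2d)$, which also holds for the sporadic groups, and any $x$ above one factor works.
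\end{proof}

\begin{lemma}\label{common}
Let $\rho$ be a random irreducible representation of a subgroup $K\le G$, with any law such that $2\le\dim\rho\le e^\Delta$. Some nontrivial irreducible $\psi$ occurs in $\rho\otimes\bar\rho$ with probability at least $\exp(-6\sqrt{\ell\Delta})$.
\end{lemma}
\begin{proof}
Let $p$ be the largest such probability and $j=\lceil\sqrt{\ell/\Delta}\rceil$. Take independent copies $\rho_1,\dots,\rho_j$ of $\rho$, and put $\sigma_i=\rho_1\otimes\dots\otimes\rho_i$. For a fixed $\sigma$ of dimension at most $e^{j\Delta}$, the probability that $\sigma\otimes\bar\sigma$ and $\rho\otimes\bar\rho$ share a nontrivial constituent is at most $p'=e^{2j\Delta}p$.

If $\sigma_{i-1}$ is irreducible and $\sigma_i$ is not, then $\sigma_{i-1}\otimes\bar\sigma_{i-1}$ and $\rho_i\otimes\bar\rho_i$ share a nontrivial constituent. So $\sigma_j$ is reducible with probability at most $jp'$. If $\sigma_j$ is isomorphic to a given irreducible $\sigma$, then every $\rho_i\otimes\bar\rho_i$ is contained in $\sigma\otimes\bar\sigma$, which has probability at most $(p')^j$. Hence $1\le jp'+e^\ell(p')^j$. This forces $p'\ge e^{-\ell/j}/(3j)$, and the lemma follows.
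\end{proof}

\begin{proof}[Proof of Proposition \ref{container}]
We maintain a subgroup $K$, a subfamily, and for each member an irreducible constituent $\rho$ of its restriction to $K$. Initially $K=N$. If at least half of these constituents are one-dimensional, stop and take $H=K$.

Otherwise apply Lemma \ref{common} to a uniformly chosen member with $\dim\rho\ge2$, and keep the members with $\psi\subseteq\rho\otimes\bar\rho$. By Lemma \ref{cfsg}, $\psi$ contains a linear character $\phi$ of a subgroup $K_1$ with $\log[K:K_1]\le C\Delta^3$. So each retained $\rho$ has a nonzero traceless matrix $U$ with $\rho(g)U\rho(g)^{-1}=\phi(g)U$ for $g\in K_1$. It is therefore reducible on $\ker\phi$. If some retained $\rho$ is irreducible on $K_1$, then its $U$ is invertible, and determinants show that $\phi$ has order at most $e^\Delta$. In that case replace $K$ by $\ker\phi$, and otherwise by $K_1$. Replace each $\rho$ by a constituent of at most half its dimension.

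There are at most $2\Delta$ rounds. Each adds at most $C\Delta^3$ to $\log[N:K]$ and keeps a fraction at least $\frac12\exp(-6\sqrt{\ell\Delta})$ of the members.
\end{proof}

\section{Random Walk on the Abelian Cover}\label{s:cover}

Fix $N\le G$ with $\log[G:N]\le\Lambda$, and let $\Omega=N\backslash G$ and $\tO=N'\backslash G$. The abelian group $N_\ab$ acts on $\tO$ on the left. This action commutes with the walk and is simply transitive on each fiber over $\Omega$. Let $\gamma$ be the spectral gap of the walk on $\tO$, and let
\[
\DD(n)=\max_{x\in\tO}\big(\log|\tO|-\HH(P^n(x,\cdot))\big),\qquad D_*=\ell^{1-33c},\qquad T=5\Lambda .
\]
Call $n$ \emph{regular} if it is a multiple of $2T$ and $\ell^{1-c}\le n\le e^{3m}$. We prove two statements.

\begin{prop}\label{cover}
Fix $\ep,\delta\in(0,1)$. Whp, $t^N_\mix\le e^{2m}$ and the following hold for all regular $n$.
\begin{enumerate}
\item[(i)] If $d_N(n/(1+\ep))\le1-\delta$, then $\DD(n)=o(D_*)$.
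\item[(ii)] If $\DD(n)\le D_*$, then $d_N((1+\ep)n)=o(1)$.
\end{enumerate}
\end{prop}

\begin{prop}\label{determ}
Let $c=1/1000$. For every deterministic regular $n$ there is a deterministic number $\bar\DD$ such that $\DD(n)=\bar\DD+o(D_*)$ whp.
\end{prop}

\subsection{Preliminaries}

\begin{lemma}\label{good}
There is $\delta_0=\delta_0(\eta)\in(0,1/100]$ such that the following event $\GG$ holds whp: $P$ has norm at most $1/2$ on mean zero functions on $\Omega$, and any $\lceil(1-\delta_0)k\rceil$ of the $Z_a$ generate $G$.
\end{lemma}
\begin{proof}
The first property follows from \eqref{AR}. By \cite{Lub}, $G$ has at most $(\log_2|G|)^2j^{r(G)+2}$ maximal subgroups of index $j$. So the second property fails with probability at most
$\binom{k}{\lfloor\delta_0k\rfloor}4\ell^2\sum_{j\ge2}j^{r(G)+2-(1-\delta_0)k}$.
By \eqref{standing} and \eqref{range}, this tends to $0$ if $\delta_0$ is small.
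\end{proof}

We have $L^2(\tO)=\bigoplus_\lambda\pi_\lambda$, where $\pi_\lambda=\Ind_N^G\lambda$ and $\lambda$ runs over the linear characters of $N$. From now on $\lambda\ne1$. Then $\pi_\lambda$ has no invariant vector, and we let $\gamma_\lambda$ be the least eigenvalue of $\EE$ on it. On $\GG$ we have $\gamma\ge\min\{1/2,\min_\lambda\gamma_\lambda\}>0$. For a unit vector $v\in\pi_\lambda$ put $|g|_v=\|\pi_\lambda(g)v-v\|$. This function of $g$ is subadditive and invariant under inversion.

\begin{lemma}\label{unique}
On $\GG$, let $|S|\ge0.99k$, and let $v,v'\in\pi_\lambda$ be unit vectors with $\EE_S(v),\EE_S(v')\le x^2/2$. Then $\big||g|_v-|g|_{v'}\big|\le24x$ for all $g$.
\end{lemma}
\begin{proof}
For a unit vector $w\in\pi_\lambda$, the function $|w|$ lives on $\Omega$ and $\EE(|w|)\le\EE(w)$. Hence $1-\|w\|_1^2\le2\EE(w)$. If $w_1,w_2$ are orthonormal and $w$ is a uniform unit vector in their span, then
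$\E\|w\|_1=\frac23\big\|(|w_1|^2+|w_2|^2)^{1/2}\big\|_1\le\frac23\sqrt2$.
So the second eigenvalue of $\EE$ on $\pi_\lambda$, if there is one, is at least $1/18$. That of $\EE_S$ is at least $1/18-1/50\ge1/30$. Consequently $v$ and $v'$ are, up to phases, within $6x$ of the same eigenvector of $\EE_S$.
\end{proof}

\begin{lemma}\label{apriori}
Whp $\gamma\ge e^{-m}$, and hence $t_\mix^N\le e^{2m}$.
\end{lemma}
\begin{proof}
Let $S$ consist of the first $\lceil(1-\delta_0)k\rceil$ indices. Let $v\in\pi_\lambda$ be a unit minimizer of $\EE_S$, chosen as a function of $(Z_a)_{a\in S}$. On $\GG\cap\{\gamma_\lambda<e^{-m}\}$, Lemma \ref{unique}, applied to $v$ and a minimizer of $\EE$, gives $|Z_a|_v\le y:=e^{-m/3}$ for every $a\in[k]$.

Condition on $(Z_a)_{a\in S}$, and suppose that these elements generate $G$ and satisfy this bound. The mean of $|g|_v^2$ over $G$ is $2$. Along a word in these elements, $|\cdot|_v$ changes by at most $y$ at each step. So for $0\le i\le1/(4y)$ there is $g_i$ with $|g_i|_v\in[4iy,4iy+y]$. The translates of $\{z:|z|_v\le y\}$ by the $g_i$ are disjoint, so this set has density at most $4y$. All the remaining generators fall in it with probability at most $(4y)^{\lfloor\delta_0k\rfloor}\le e^{-2\ell}$. Sum over $\lambda$.
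\end{proof}

\subsection{Concentration of Information}
Work on $\GG$. Start at $x\in\tO$, above $\xi_0\in\Omega$. Cut the jumps into blocks $b_1,\dots,b_j$, each a word of length $T$, where $j\le e^{3m}$. Let $\xi_i=\xi_{i-1}b_i$.

Define a law $\Q$ as follows. The points $\xi_1,\dots,\xi_j$ are independent and uniform. Given them, the $b_i$ are independent, and $b_i$ is uniform among the words leading from $\xi_{i-1}$ to $\xi_i$. On $\Omega$ we have $\big||\Omega|P^T(\xi,\xi')-1\big|\le e^{-2\Lambda}$. Hence
\begin{equation}\label{PQ}
\text{the true law of the blocks has density }1+O(e^{-\Lambda})\text{ with respect to }\Q .
\end{equation}
Under $\Q$ we can write $b_i$ as a function of $(\xi_{i-1},\xi_i,U_i)$, where the coordinates $\omega_i=(\xi_i,U_i)$ are independent.

\begin{lemma}\label{conc}
There is $V=\ell^{1+30c+o(1)}$ such that the following holds on $\GG$. Let $n$ be regular, let $Y$ have law $P^n(x,\cdot)$ on $\tO$, and let $I=-\log P^n(x,Y)$. Then
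\[
\E e^{\theta(I-\E I)}\le2e^{V\theta^2}\qquad\text{for }|\theta|\le\ell/V .
\]
In particular, for $0\le y\le2\ell$, each of the events $\pm(I-\E I)\ge y$ has probability at most $2e^{-y^2/(4V)}$.
\end{lemma}
\begin{proof}
By \eqref{PQ} it suffices to prove the bound without the factor $2$ under $\Q$, with $j=n/T$ and $I=-\log\Q(Y)$. Let $W_i=(\xi_{i-1},b_i,b_{i+1})$, omitting the last entry if $i=j$, and let $I_i=-\log\Q(Y\mid W_i)$.

We first show that $I_i$ does not depend on $\omega_i$. For $i=j$ this holds because multiplication by $b_j$ is a bijection. Let $i<j$. Given $W_i$, the law of the other blocks depends only on $\xi_{i-1}$ and $\xi_{i+1}$. Changing $\omega_i$ replaces $b_ib_{i+1}$ by another path between these two points. Since $N_\ab$ is abelian, this translates $Y$ by an element of $N_\ab$ that depends only on the two paths. The conditional law of $Y$ is translated by the same element, so $I_i$ is unchanged.

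Put $\iota_i=I-I_i=\log\big(\Q(W_i\mid Y)/\Q(W_i)\big)$. Then $\iota_i\le\Lambda':=3\Lambda+2T\log(2k)$. The $W_i$ with $i$ in one residue class modulo $3$ are independent. Conditioning on $Y$ gives a law of density at most $e^I$. Superadditivity of relative entropy therefore gives $\sum_i\E[\iota_i\mid Y]\le3I$. Let $\phi(z)=e^z-z-1$. Since $\E[e^{-\iota_i}\mid Y]\le1$, we also have $\sum_i\E[\phi(-\iota_i)\mid Y]\le3I$.

For $\iota\le\Lambda'$ and $|\theta|\le1/\Lambda'$ we have $\phi(-\theta\iota)\le(2+\Lambda')\theta^2\phi(-\iota)$. For $\iota\le0$ this follows from the power series. For $\iota\ge0$ it follows from $\phi(-\theta\iota)\le\theta^2\iota^2$ and $\iota^2\le(2+\iota)\phi(-\iota)$. The modified logarithmic Sobolev inequality \cite[Theorem 6.6]{BLM} holds for any $I_i$ not depending on $\omega_i$. With $a=3(2+\Lambda')$ it gives
\[
\operatorname{Ent}(e^{\theta I})\le\sum_i\E\big[e^{\theta I}\phi(-\theta\iota_i)\big]\le a\theta^2\,\E[Ie^{\theta I}].
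\]
For $\psi(\theta)=\log\E e^{\theta I}$ this says $(\psi/\theta-a\psi)'\le0$. Integrating from $0$ yields $(1-a\theta)\psi(\theta)\le\theta\E I$. As $\E I\le\ell$, we get $\psi(\theta)-\theta\E I\le2a\ell\theta^2$ for $|\theta|\le1/(2a)$. Take $V=2a\ell$.
\end{proof}

\subsection{Counting Small Eigenvalues}
We show next that one small eigenvalue forces exponentially many. Put $u=\ell^{1-c}/\log\ell$.

\begin{lemma}\label{many}
Whp, either $\gamma\ge1/(4m)$, or there are $\beta>mu$ and $y\in[u,2\ell]$ such that $\gamma\ge u/(4\beta)$ and at least $e^{y/2}$ characters satisfy $\gamma_\lambda\le y/\beta$.
\end{lemma}

The proof uses a growth estimate. For $0<\delta\le\delta_0$ define
\[
x_\delta(Z,\lambda)=\min\big\{x\ge0:\text{ some unit }v\in\pi_\lambda\text{ has }|Z_a|_v>x\text{ for at most }\delta k\text{ indices }a\big\}.
\]
This is positive on $\GG$. By Markov's inequality, $x_\delta^2\le2\gamma_\lambda/\delta$.

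\begin{lemma}\label{growth}
For fixed $\delta\le\delta_0$ there is $s=s(\delta)$ such that the following holds on $\GG$. Suppose $\gamma_\lambda\le1/m$, and let $v$ attain $x=x_\delta(Z,\lambda)$. If $U$ is uniform on $[0,2s]$ and independent of $X$, then $|X_U|_v\ge27x$ with probability at least $1/(8e)$, given $Z$.
\end{lemma}
\begin{proof}
Put $y=27x$ and $p=\P(|X_U|_v\ge y)$. Let $\varsigma$ be the first time that $|X_t|_v\ge2y$. For every $t$, one of $|X_{\varsigma+t}|_v$ and $|X_\varsigma^{-1}X_{\varsigma+t}|_v$ is at least $y$. Averaging over $t\in[0,s]$ gives $\P(\varsigma\le s)\le4p$. So it suffices to show $\P(\varsigma\le s)\ge1/(2e)$.

Let $S=\{a:|Z_a|_v\le4y\}$. A jump with index outside $S$ before time $s$ forces $\varsigma\le s$, so we may assume $k-|S|\le k/s$. Then, with probability at least $1/e$, $X$ agrees up to time $s$ with the walk $X^S$ in which such jumps are suppressed. This event is independent of $X^S$.

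It remains to rule out that $|X^S_t|_v$ reaches $2y$ by time $s$ with probability at most $1/2$. If so, the strong Markov property gives $\P(|X^S_s|_v>6yi)\le2^{-i}$ for all $i$. Hence $M:=\E|X_s^S|_v^2\le216y^2\le1$. Let $\mathcal L$ be the operator of the form $\EE_S$, and let $w=e^{-s\mathcal L/2}v$. The spectral theorem gives
\[
\|w\|^2=1-M/2\ge1/2,\qquad\EE_S(w)\le M/(2s).
\]
By the minimality of $x$, more than $\delta k$ generators move $w/\|w\|$ by at least $x$. If $s\ge2/\delta$, at least $\delta k/2$ of them lie in $S$, so $\EE_S(w)\ge\delta x^2/8$. For $s$ a large multiple of $1/\delta$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{many}]
We may assume $N_\ab$ is nontrivial. On $\GG$ define $\beta=\beta(Z)$ by $\sum_\lambda e^{-\beta\gamma_\lambda}=e^{-u/4}$, and define the probability vector $p_\lambda(Z)=e^{u/4-\beta\gamma_\lambda}$. Off $\GG$ put $p_\lambda=0$. Call $\lambda$ \emph{slow} if $\beta\gamma_\lambda\le u$ and $\gamma_\lambda\le1/m$. We claim that
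\begin{equation}\label{noslow}
M:=\E\sum_{\lambda\text{ slow}}p_\lambda(Z)\longrightarrow0 .
\end{equation}

Fix $\delta\le\delta_0/4$. Let $a\in[k]$ be uniform, and let $w$ be an independent word distributed as the jumps of the walk up to the time $U$ of Lemma \ref{growth}. Form $Z'$ by replacing $Z_a$ with $Z_aw(Z)$, unless $a$ occurs in $w$, in which case $Z'=Z$. Given $(a,w)$ this is a bijection of $G^k$, whose inverse is given by $(a,w^{-1})$. So $(Z,Z')$ is exchangeable, and $Z'$ is independent of $a$.

\smallskip\noindent\textbf{Step 1: the move barely changes the weights.}
Use primes for quantities computed from $Z'$. Let $\zeta=\sqrt{\log\ell}/\ell^{1-c}$, so that $\zeta k\to\infty$ and $\zeta u\to0$. If $v_\lambda$ is a unit minimizer of $\EE$ on $\pi_\lambda$, then
\[
\gamma_\lambda'\le\gamma_\lambda+e_\lambda,\qquad e_\lambda:=|Z_a'|_{v_\lambda}^2/(2k),\qquad\E[e_\lambda\mid Z]=O_\delta(\gamma_\lambda/k).
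\]
The last bound follows from subadditivity and the Cauchy--Schwarz inequality. So for each $\lambda$ we have $\gamma'_\lambda\le(1+\zeta)\gamma_\lambda$ with conditional probability $1-o(1)$. Also, whp $\sum p_\lambda e_\lambda\le\zeta\sum p_\lambda\gamma_\lambda$. On the latter event Jensen's inequality gives
\[
\sum_\lambda e^{-(1-\zeta)\beta\gamma'_\lambda}\ge e^{-u/4}\exp\Big(\beta\sum_\lambda p_\lambda(\zeta\gamma_\lambda-e_\lambda)\Big)\ge e^{-u/4}.
\]
Thus $\beta'\ge(1-\zeta)\beta$ whp. By exchangeability, whp $Z,Z'\in\GG$ and $\beta'\le\beta/(1-\zeta)$. On this event, every slow $\lambda$ with $\gamma'_\lambda\le(1+\zeta)\gamma_\lambda$ has $p_\lambda(Z')\ge p_\lambda(Z)/2$.

\smallskip\noindent\textbf{Step 2: the move makes $a$ exceptional.}
Choose $v'$ attaining $x'=x_{2\delta}(Z',\lambda)$, as a function of $(Z',\lambda)$. Call an index $b$ \emph{heavy} for $\lambda$ if $|Z'_b|_{v'}>x'$. Since $a$ is independent of $Z'$,
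\begin{equation}\label{heavy}
\E\sum_\lambda p_\lambda(Z')\,\mathbf 1\{a\text{ is heavy for }\lambda\}\le2\delta .
\end{equation}
Let $\lambda$ be slow for $Z\in\GG$, and let $v$ attain $x=x_\delta(Z,\lambda)$. Then $x'\le x$. All but $3\delta k+1$ of the $Z_b$ move both $v$ and $v'$ by at most $x$, so Lemma \ref{unique} applies to $v,v'$. By Lemma \ref{growth}, with conditional probability at least $1/(8e)-\delta-o(1)$, the index $a$ does not occur in $w$, $|Z_a|_v\le x$, and $|w(Z)|_v\ge27x$. Then $|Z_a'|_{v'}\ge2x>x'$, so $a$ is heavy. By Step 1, the left side of \eqref{heavy} is at least $\frac12(1/(8e)-\delta)M-o(1)$. As $\delta$ is arbitrarily small, \eqref{noslow} follows.

\smallskip\noindent\textbf{Step 3: conclusion.}
Every $\lambda$ has $\gamma_\lambda\ge u/(4\beta)$. If $\beta\le mu$, we obtain the first alternative. Otherwise every $\lambda$ with $\beta\gamma_\lambda\le u$ is slow. By \eqref{noslow}, whp in this case
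\[
\tfrac12e^{-u/4}\le\sum_{\beta\gamma_\lambda>u}e^{-\beta\gamma_\lambda}\le\int_u^\infty\#\{\lambda:\beta\gamma_\lambda\le y\}\,e^{-y}\,dy .
\]
So the count in the integrand is at least $e^{y/2}$ for some $y\ge u$, and necessarily $y\le2\ell$.
\end{proof}

\subsection{Proof of Proposition \ref{cover}}
Work on $\GG$ and on the events of Lemmas \ref{apriori} and \ref{many}.

(i) Fix a starting point $x$, and let $o_j=\sum_y\min\{P^j(x,y),1/|\tO|\}$. This is nondecreasing in $j$. By time $n/(1+\ep)$ the walk has made at most $n$ jumps, with probability $1-o(1)$. So the hypothesis gives $\sum_{j\le n}o_j\ge\delta/2$, and hence $o_n\ge e^{-4m}$. With $I$ as in Lemma \ref{conc}, let $D=\log|\tO|-\E I$. Splitting according to whether $I\ge\E I+D/2$ gives
\[
o_n\le2e^{-D^2/(16V)}+e^{-D/2}.
\]
Therefore $D\le C\sqrt{Vm}=\ell^{1/2+15.51c+o(1)}=o(D_*)$.

(ii) We first show that
\begin{equation}\label{product}
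\gamma n\ge\ell^{1-32c-o(1)} .
\end{equation}
This is clear if $\gamma\ge1/(4m)$. Otherwise take $\beta,y$ from Lemma \ref{many}. Note that $y/\beta=o(1)$, and that $D_*$, $\sqrt V$ and $\Lambda$ are all $o(y)$. For each $\lambda$ with $\gamma_\lambda\le y/\beta$, let $v_\lambda\in\pi_\lambda$ be a unit eigenfunction for $\gamma_\lambda$. These are orthonormal, and $|v_\lambda|$ is constant on fibers. So there is $x\in\tO$ at which at least $e^{y/2-\Lambda}$ of them attain their maximum modulus.

Let $h$ be the density of $P^n(x,\cdot)$, set to zero where it exceeds $e^{y/4}$. By Lemma \ref{conc} and $\DD(n)\le D_*$, this removes mass at most $2e^{-y^2/(256V)}$. Suppose $2ny/\beta\le y^2/(512V)$. For each of the chosen eigenfunctions,
\[
|\langle h,v_\lambda\rangle|\ge\|v_\lambda\|_\infty\big((1-\gamma_\lambda)^n-2e^{-y^2/(256V)}\big)\ge\tfrac12e^{-y^2/(512V)}=e^{-o(y)},
\]
as $y\le2\ell\ll V$. Bessel's inequality gives $e^{y/2-o(y)}\le\|h\|_2^2\le e^{y/4}$, a contradiction. Hence $n\ge\beta y/(1024V)$. So $\gamma n\ge u^2/(4096V)$, which is \eqref{product}.

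By Lemma \ref{conc}, each $P^n(x,\cdot)$ dominates a measure of mass $1-o(1)$ with density at most $e^{2D_*}$. The same then holds for the law at time $(1+\ep/2)n$. A further time $\ep n/2$ brings this measure within $L^2$ distance $e^{D_*-\ep\gamma n/2}$ of a constant. By \eqref{product} this is $o(1)$. \qed

\subsection{Proof of Proposition \ref{determ}}
We replace the walk by a sum of independent elements of $N_\ab$, which we write additively.

Lifting a closed path in $\Omega$ to $\tO$ moves its starting point by an element of $N_\ab$, called its \emph{holonomy}. The holonomy does not depend on the lift or on the starting vertex. It changes sign under reversal and is additive when a closed path is cut into closed paths. Let
\[
J=2\Lambda^4,\qquad K=2(J-1)T,\qquad\alpha=n/(2TJ).
\]
A \emph{loop} is a pair $(\xi,w)$, where $w$ is a word of length $K$ and $\xi w=\xi$. Take a Poisson process of loops in which each loop has intensity $\alpha(2k)^{-K}$, and let $R$ be the sum of their holonomies. Entropies are computed given $Z$. The proposition follows from the next two lemmas and Chebyshev's inequality, because $K^3\ell/\sqrt k=O(\ell^{0.9505})$ and $D_*=\ell^{0.967}$.

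\begin{lemma}
On $\GG$ we have $\HH(P^n(x,\cdot))=\HH(R)+o(D_*)$ for every $x\in\tO$.
\end{lemma}
\begin{proof}
Under $\Q$ run $j=n/(2T)$ blocks from $x$, with endpoint $Y$. For an even residue $a$ modulo $J$, let $W^a$ consist of the pairs $(\xi_{i-1},b_i)$ with $i\equiv a$. These $J/2$ variables are independent, so one of them has mutual information at most $2\ell/J$ with $Y$. Let $W$ be that variable together with $\xi_j$.

Sample two paths that are conditionally independent given $W$. Their endpoints lie in one fiber and have mutual information at most $2\ell/J+\Lambda$. Let $Y^*\in\tO$ be the endpoint of the first path followed by the reversal of the second. It is a function of the two endpoints. If the paths were instead independent and conditioned to have the same $\xi_j$, then $Y^*$ would be the endpoint of $2j$ blocks under $\Q$, conditioned on $\xi_{2j}=\xi_0$. By \eqref{PQ} that law is at most $2|\Omega|P^n(x,\cdot)$. So the relative entropy of $Y^*$ with respect to $P^n(x,\cdot)$ is at most $2\ell/J+2\Lambda+1\le y:=3\ell/J$.

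The variational formula for relative entropy and Lemma \ref{conc}, with $\theta=\pm\sqrt{y/V}$, show that $\E[-\log P^n(x,Y^*)]$ is within $3\sqrt{Vy}$ of $\HH(P^n(x,\cdot))$. Therefore
\[
|\HH(Y^*)-\HH(P^n(x,\cdot))|\le3\sqrt{Vy}+y=\ell^{1-45c+o(1)}.
\]

The blocks shared by the two paths cancel. So $Y^*$ is the translate of $x$ by a sum of holonomies: two from the ends, and $j_0=\alpha+O(1)$ from the loops between consecutive shared blocks. The two ends have entropy $O(K\log k)$. The other loops are i.i.d., and each takes any given value with probability $(1+O(Je^{-2\Lambda}))(2k)^{-K}$. Replacing them by uniform loops changes the entropy by $o(1)$.

Let $h(i)$ be the entropy of the total holonomy of $i$ independent uniform loops. It is nondecreasing, concave and at most $\ell$, so $|h(i)-h(j_0)|\le\ell|i-j_0|/j_0$. The number of loops in $R$ is Poisson with mean $j_0+O(1)$, and has entropy $O(m)$. Thus
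$|\HH(R)-\HH(Y^*)|=O(K\log k+\ell/\sqrt\alpha)=o(D_*)$.
\end{proof}

\begin{lemma}
As a function of $Z$, the entropy $\HH(R)$ has variance $O(K^6\ell^2/k)$.
\end{lemma}
\begin{proof}
Let $R^-$ be the part of $R$ coming from loops that avoid the index $k$. Its law does not depend on $Z_k$. By symmetry and the Efron--Stein inequality, the variance is at most $k\,\E(\HH(R)-\HH(R^-))^2$. The difference lies in $[0,\ell]$. We show that it is $O(K^3\ell/k)$ except with probability $O(e^{-k/(CK)})$, which suffices.

For independent $Y,U\in N_\ab$, let $\II(Y|U)=\HH(Y+U)-\HH(U)$. This is the mutual information of $Y$ and $Y+U$. It increases when an independent summand is added to $Y$, and decreases when one is added to $U$. Hence it is subadditive over independent summands of $Y$ (compare \cite{KV}). Now let $Y_1,\dots,Y_j$ be arbitrarily dependent, and let $U_1,\dots,U_j$ be independent of them and of each other. Data processing gives
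\begin{equation}\label{dependent}
\II\Big(\sum Y_i\,\Big|\sum U_i\Big)\le\HH\big((Y_i+U_i)_i\big)-\sum\HH(U_i)\le\sum\II(Y_i|U_i).
\end{equation}

\smallskip\noindent\textbf{Step 1: most elements add little entropy.}
Let $k_0=k-\lceil k/K\rceil$ and $\nu=\alpha(2k)^{-K}/(4K)$. Let $R_i$ be the Poisson sum of holonomies over loops with indices in $[i]$, each with intensity $\nu$. For $z\in G$, let $Y(z)$ be the same kind of sum over closed paths of length $K$ whose first step is $z^{\pm1}$ and whose other steps have indices in $[k_0]$.

Put $g_i(z)=\II(Y(z)|R_i)$ for $i\ge k_0$. This function is determined by $Z_1,\dots,Z_i$ and decreases with $i$. Since $R_{i+1}$ is the sum of $R_i$, $Y(Z_{i+1})$ and an independent term, $\sum_ig_i(Z_{i+1})\le\ell$. Put $y=16K\ell/k$. Then at most $k/(16K)$ indices $i$ have $g_i(Z_{i+1})>y$.

Suppose $g_{k-1}>y$ on at least a quarter of $G$. Then so is every earlier $g_i$, and each of the at least $k/K-1$ steps $k_0\le i\le k-2$ has conditional probability at least $1/4$ of giving $g_i(Z_{i+1})>y$. By Chernoff's bound this situation has probability at most $e^{-k/(CK)}$. Outside it, we can write
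\[
Z_k=z_1z_2z_3\qquad\text{with}\qquad g_{k-1}(z_i)\le y\quad(i=1,2,3),
\]
since each factor is uniform when $z_1,z_2$ are chosen uniformly and independently. By \eqref{AR} we may also assume that the walks on $\Omega$ with indices in $[k]$ and in $[k_0]$ have all transition probabilities between $1/(2|\Omega|)$ and $2/|\Omega|$ after $K/2-1$ or more steps.

\smallskip\noindent\textbf{Step 2: cutting loops into triangles.}
Take a loop that uses the index $k$. Replace each step $Z_k^{\pm1}$ by the corresponding three steps $z_i^{\pm1}$. The result is a closed path of even length. Choose a uniform hub in $\Omega$, and join it to the successive vertices by independent uniform paths with indices in $[k_0]$, of lengths $K/2$ and $K/2-1$ alternately. Each edge and its two paths form a closed path of length $K$, which we call a triangle. The holonomy of the loop is the sum of those of its triangles.

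Doing this independently for all such loops gives $R-R^-=\sum_{j\le K}\sum_{i=0}^3Y_{j,i}$. Here $Y_{j,0}$ collects the triangles on the $j$-th step when its index is not $k$. For $i\ge1$, $Y_{j,i}$ collects those on the part $z_i^{\pm1}$ of the $j$-th step when its index is $k$. Each $Y_{j,i}$ is a Poisson sum.

The loops whose $j$-th step is a given labeled edge have total intensity at most $\alpha/(k|\Omega|)$. Requiring the index $k$ at some other position multiplies this bound by $K/k$. Given the edge, a particular triangle is chosen with probability at most
$4|\Omega|(2k_0)^{1-K}\le12|\Omega|(2k)^{1-K}$.
So for $i\ge1$ the intensity of $Y_{j,i}$ is at most $96K$ times that of $Y(z_i)$. The intensity of $Y_{j,0}$ is at most $96K^2/k$ times that of $R_{k-1}$. By subadditivity in the first case, and concavity of entropy in the intensity in the second,
\[
\II(Y_{j,i}|R_{k-1})\le96Ky\quad(i\ge1),\qquad\II(Y_{j,0}|R_{k-1})\le96K^2\ell/k .
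\]
Finally $R^-$ is a sum of $4K$ independent copies of $R_{k-1}$. So \eqref{dependent} gives $\HH(R)-\HH(R^-)=O(K^3\ell/k)$.
\end{proof}

\section{Proofs of the Main Results}

Passing to subsequences, we may assume that either $k\le\ell^{O(1)}$ or $\log k\gg\log\ell$. In the second case there is cutoff at $\log_k|G|$, as recalled in the introduction. All three theorems then follow, since $t^N_\mix\le t_\mix(1/4)$ and $t_0(k,|G_\ab|)\le t_0(k,|G|)=(1+o(1))\log_k|G|$ (see \cite[\S4.1]{HH}). So assume $k\le\ell^{O(1)}$.

\begin{proof}[Proof of Theorem \ref{reduction}]
We prove the convergence for every $c\le1/100$ satisfying \eqref{range} and every admissible $N$. The theorem is the case $c=1/100$. Put $T_*=\max\{\log_k|G|,t^N_\mix\}$, and fix $\ep,\delta\in(0,1/2)$. By the two parts of Proposition \ref{cover}, whp $T_*\le e^{2m}$ and, for all $t\in[\frac12\log_k|G|,e^{2m}]$,
\begin{equation}\label{sharp}
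d_N(t)\le1-\delta\quad\Longrightarrow\quad d_N((1+\ep)t)=o(1).
\end{equation}
Take $t=T_*$ and apply Proposition \ref{reduce}. This gives $d((1+\ep)^2T_*)=o(1)$.

For the lower bound, suppose first that $T_*=\log_k|G|$. At time $(1-\ep)T_*$ the walk lies, with probability $1-o(1)$, in a ball of size at most $(2k+1)^{(1-\ep/2)T_*}=o(|G|)$. Suppose instead that $T_*=t^N_\mix$. Then $d((1-\ep)T_*)\ge d_N((1-\ep)T_*)>1-\delta$, because otherwise \eqref{sharp} would give $t^N_\mix\le(1-\ep^2)T_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $c=1/1000$ and an admissible $N$, and let $t_*$ be a median of $T_*$. By the previous proof it suffices to show that $T_*/t_*\to1$ in probability.

Suppose that a deterministic $t\le e^{2m}$ has $\P(T_*\le t)$ bounded away from $0$ along a subsequence. Choose a regular $n\in[(1+\ep)t,(1+2\ep)t]$. By Proposition \ref{cover}(i), $\DD(n)=o(D_*)$ with probability bounded away from $0$. By Proposition \ref{determ} this then holds whp. Proposition \ref{cover}(ii) gives $T_*\le(1+\ep)(1+2\ep)t$ whp along the subsequence.

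With $t=t_*$ this is the upper bound. With $t=(1-\delta)t_*$ and $\ep$ small it contradicts the definition of the median, so $\P(T_*\le(1-\delta)t_*)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nilpotent}]
Write $\bar r=\bar r(G)$ and $Q_i=G_i/G_{i+1}$. The exponent of each $Q_i$ divides that of $G_\ab$, so $\log|G_\ab|\ge\ell/\bar r\ge\ell^{0.996}$. By \cite[Theorem A]{HOT}, an abelian group $A$ exhibits cutoff whp at $t_0(k,|A|)$ if $1\ll\log k\ll\log|A|$, $r(A)\ll\log|A|$ and $k-r(A)$ has order $k$. This applies to $G_\ab$.

Suppose $k\ge\ell^{0.99}$, and let $H\le G$ have index $j$. The image of $H\cap G_i$ in $Q_i$ has index dividing $j$, so it contains $jQ_i$. The commutator map $Q_i\times Q_1\to Q_{i+1}$ is bilinear and its image generates $Q_{i+1}$. So the image of $H'\cap G_{i+1}$ contains $j^2Q_{i+1}$, and $[G':H']\le j^{2\bar r}$. Thus $N=G$ is admissible for $c=1/100$, and the proof of Theorem \ref{reduction} gives cutoff at \eqref{HHtime}.

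Suppose $k<\ell^{0.99}$. The generators generate $G_\ab$, and hence $G$, whp. Since $L\le\bar r$,
\[
2k\big(5\max\{\log\ell,L\}+\log(2k)\big)\le\log|G_\ab| .
\]
Under this degree condition, \cite[Theorem 2.3]{HHS} shows that for fixed $\ep\in(0,1)$ and small $\delta>0$, and for $|G|$ large, $t_\mix(\ep)$ lies between the $\ep$- and $(\ep-\delta)$-mixing times on $G_\ab$. So there is cutoff at $t_0(k,|G_\ab|)$. The counting bound in the proof of Theorem \ref{reduction} shows that this time is at least $(1-o(1))\log_k|G|$, so it agrees asymptotically with \eqref{HHtime}.
\end{proof}

\end{document}
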